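\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\Q{{\mathbb Q}}
\def\M{{\mathbb M}}
\def\R{{\mathbb R}}
\def\L{{\mathcal L}}
\def\ve{{\varepsilon}}
\def\one{{\mathbf 1}}

\title{Traveling waves and quasi-stationary distributions for L\'evy processes:
equivalence and microscopic selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Groisman and Jonckheere proved that the F-KPP equation with branching rate $r$ has a
traveling wave of velocity $c$ exactly when the underlying L\'evy process, drifted by $-c$
and killed below zero, has a quasi-stationary distribution (QSD) of rate $r$, and that the
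two minimal objects occur for the same parameters. We remove their assumptions of a
Gaussian part and of exponential moments, and relate the two objects by an explicit
identity. Our main result is that the minimal objects are selected by finite particle
systems. For non-lattice integrable motions, the equilibrium of $N$ particles with pairwise
selection converges to the minimal wave, and that of $N$ branching particles with removal
of the leftmost converges to the minimal QSD. The Fleming--Viot system selects the same QSD.
\end{abstract}

\section{Introduction}

Let $X$ be a real L\'evy process with generator $\L$, let $\L^*$ be the generator of $-X$,
and fix $r>0$. The associated F-KPP equation is
\begin{equation}\label{kpp}
\partial_t u=\L^*u+r(u^2-u).
\end{equation}
A \emph{traveling wave} with velocity $c$ is a distribution function $w$ such that
$\L^*w+cw'+rw(w-1)=0$ in the sense of distributions. Now put $Y_t=X_t-ct$ and
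$\tau=\inf\{t\colon Y_t\le0\}$. A probability $\nu$ on $(0,\infty)$ is a
\emph{quasi-stationary distribution} (QSD) with mean absorption time $1/r$ if
$\P^\nu(Y_t\in\cdot\,,\tau>t)=e^{-rt}\nu$ for all $t\ge0$. Set
\[
\psi(\beta)=\log\E e^{\beta X_1}\in(-\infty,\infty],\qquad
\Gamma(c)=\sup_{\beta\ge0}\,\{c\beta-\psi(\beta)\}.
\]

Groisman and Jonckheere \cite{GJ} showed that each of these two objects exists if and only
if $r\le\Gamma(c)$, so that minimal velocity corresponds to minimal mean absorption time.
They assume that $X$ is centered, has a Gaussian part, and has exponential moments on both
sides. More is known about each object separately. Waves were constructed in
\cite{Ky,JS}, and their existence and uniqueness fall under the theory of the smoothing
transform \cite{ABM}. Minimal QSDs were found in \cite{KP} under regularity conditions, and
all QSDs of spectrally positive processes in \cite{Ya}.

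The explanation offered in \cite{GJ2} for this correspondence is that both minimal objects
should be \emph{selected} by large finite populations, in the spirit of Brunet and Derrida
\cite{BD}. We consider the following systems of $N\ge2$ particles, and write $\mu^N_t$ for
their empirical measure.

\medskip\noindent\emph{Tournaments of order $k\in\{2,3,\dots,\infty\}$.}
The particles move as independent copies of $X$, and tournaments occur at rate $rN$. If
$k<\infty$, then $k$ particles are drawn uniformly with replacement, and the leftmost of
them is moved onto the first one drawn. If $k=\infty$, one particle is drawn, and the
leftmost of all $N$ is moved onto it. Up to the normalization of the clock, $k=2$ is the
synchronization model of \cite{GJM,BS,JS}. The case $k=\infty$ is the branching L\'evy
process in which only the $N$ rightmost particles are kept. When $\E|X_1|<\infty$, the
velocity is $c_{N,k}=\limsup_{t\to\infty} t^{-1}\E\max_i x_i(t)$, all particles starting
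from $0$.

\medskip\noindent\emph{The Fleming--Viot system.}
The particles move in $(0,\infty)$ as independent copies of $Y$. Each particle that exits is
relocated onto an independently and uniformly chosen surviving particle. For some L\'evy
processes all particles can exit at once, or relocations can accumulate. If this happens,
all particles are restarted from a fixed point $x_*>0$.

\medskip
Convergence of the velocity to the minimal one is known for many systems of this kind
\cite{BG,DR,GJM,BS}. Convergence of the equilibrium profile is harder, because the limiting
dynamics has a continuum of equilibria. For Brownian motion it was proved by Tough \cite{To}
for the Fleming--Viot system and by Berestycki and Tough \cite{BT} for $k=\infty$.
Fleming--Viot selection is also known for subcritical Galton--Watson processes \cite{AFGJ}
and under Lyapunov conditions \cite{CV}. For L\'evy motions, Jonckheere and Shneer \cite{JS}
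identify the limiting profile as a traveling wave under the hypothesis that propagation of
chaos holds in equilibrium. We know of no earlier proof of profile selection for a general
class of L\'evy motions.

Write $\bar\mu(x)=\mu((x,\infty))$ for the tail of a law $\mu$, write $\|\cdot\|$ for the
supremum norm, and let $d(\mu,\pi)=\inf_a\|\bar\mu(\cdot+a)-\bar\pi\|$. We also apply $d$ to
tails. We call $X$ \emph{non-lattice} if $X_1$ is not carried by a set $a+h\mathbb Z$. Our
standing assumption is
\begin{center}
({\bf B})\quad $Y$ is neither zero nor a non-increasing compound Poisson process.
\end{center}

\begin{theorem}\label{main}
Let $r>0$, $c\in\R$, $k\in\{2,\dots,\infty\}$, and assume {\bf B}.

\smallskip\noindent{\bf I.} The following are equivalent.
\begin{enumerate}
\item Equation \eqref{kpp} has a traveling wave with velocity $c$.
\item $Y$ has a QSD with mean absorption time $1/r$. (It can be taken absolutely continuous.)
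\item $r\le\Gamma(c)$.
\item From every starting point, the process with motion $Y$, binary branching at rate $r$
and killing in $(-\infty,0]$ dies out almost surely.
\end{enumerate}
If $\E|X_1|<\infty$, they are also equivalent to
\begin{enumerate}
\item[5.] $c_{N,k}\le c$ for every $N$.
\end{enumerate}
Minimality of $c$ given $r$, and minimality of $1/r$ given $c$, both amount to $r=\Gamma(c)$.

\smallskip\noindent{\bf II.} Let $r\le\Gamma(c)$ and let $X$ be non-lattice. The QSD $\nu$
in 2 is unique; put $\pi_\infty=\nu$. For $k<\infty$ there is, up to translation, a unique
law $\pi_k$ whose tail $v$ solves $\L^*v+cv'+r(v-v^k)=0$. In particular $\pi_2$ is the
traveling wave. If $u$ solves \eqref{kpp} with $u(0,\cdot)=1-\bar\nu$, then
$u(t,\cdot+ct)$ increases to a traveling wave. For $k<\infty$,
\begin{equation}\label{link}
\chi_1+\zeta\overset{d}{=}\min(\chi_1,\dots,\chi_k)+\eta ,
\end{equation}
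where $\chi_i\sim\pi_k$, $\eta\sim\nu$ and $\zeta\sim\P^\nu(Y_\tau\in\cdot)$ are independent.

\smallskip\noindent{\bf III.} Let $r=\Gamma(c)$ and let $X$ be non-lattice.
\begin{enumerate}
\item[(a)] Suppose $\E|X_1|<\infty$. Then $c_{N,k}\to c$. The tournament system, taken
modulo translations and permutations, has a unique stationary law, and under this law
\[
\lim_{N\to\infty}\E\,d(\mu^N,\pi_k)=0 .
\]
\item[(b)] For the Fleming--Viot system, uniformly in the initial configuration,
\[
\lim_{N\to\infty}\ \limsup_{t\to\infty}\frac1t\int_0^t\E\|\bar\mu^N_s-\bar\nu\|\,ds=0 .
\]
In particular $\E\|\bar\mu^N-\bar\nu\|\to0$ along any sequence of stationary laws.
\end{enumerate}
\end{theorem}

\begin{remark}
Part III is the main contribution. It applies to every process considered in \cite{GJ}. It
also allows pure jump motions with singular laws, and the case where the supremum defining
$\Gamma(c)$ is attained at the edge of the domain of $\psi$.
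\end{remark}

\begin{remark}
Assumption {\bf B} cannot be dropped: for $Y\equiv0$ a step function is a wave, although
$\Gamma(c)=0$. Nor can the non-lattice assumption in III. Lattice particles started together
stay on a common translate of the lattice, so they cannot approach a continuous law. We do
not treat III(a) for non-integrable $X$, and we do not discuss the existence of stationary
laws in III(b).
\end{remark}

The proof of III has two steps. A finite system cannot outrun the minimal velocity, and
this forces its tail to be light most of the time. The use of such a one-sided bound comes
from \cite{To,BT}. Then we show that light profiles relax to the minimal one. For this we
follow an ancestral line backwards in time and show that its entropy is sublinear, as in the
entropy criterion for the Liouville property of random walks \cite{KV}. The same argument
serves all the systems. The approximation of $k=\infty$ by large finite $k$ is borrowed
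from \cite{BBP}.

\section{Preliminaries}

Put $\L_c=\L-c\frac{d}{dx}$ and $\psi_c(\beta)=\psi(\beta)-c\beta$. Unless an initial
condition is displayed, $Y_0=0$. We say that $Y$ has a \emph{fall of size $x$} in a time
interval if $Y_s-Y_{s'}\ge x$ for some $s\le s'$ in that interval.

\begin{lemma}\label{basic}
(i) If $\Gamma(c)<\infty$, then $\Gamma$ is continuous at $c$. Moreover, for every $x>0$
there are $s_0,b>0$ such that, with positive probability, $Y_{s_0}>b$ and $Y$ has no fall of
size $x$ in $[0,s_0]$.

(ii) If $r\le\Gamma(c)$, the equation $\psi_c=-r$ has a smallest positive root $\theta$.
Under the measure $\Q$ with density $e^{\theta Y_t+rt}$ up to time $t$, $Y$ is a L\'evy
process with finite non-positive mean, and $\Q(Y_1<0)>0$.

(iii) If $r=\Gamma(c)$ and $\ve\in(0,1)$, then $r-\Gamma(c-a)>(1-\ve)\theta a$ for all
small $a>0$.
\end{lemma}

\begin{proof}
(i) If $Y$ were non-increasing, $\Gamma(c)=-\log\P(Y_1=0)$ would be infinite by {\bf B}.
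Hence $\P(Y_1\ge a)>0$ for some $a>0$, and $\Gamma(c+a)<\infty$. Being convex and
non-decreasing, $\Gamma$ is continuous at $c$. A c\`adl\`ag path that is not non-increasing
has a positive increment over some rational interval containing no fall of size $x$. This
gives the second claim.

(ii) The function $\psi_c$ takes a value $\le-r$. When $r=\Gamma(c)$ this is because it is
lower semicontinuous and, as $\P(Y_1>0)>0$, tends to $+\infty$. It is continuous on any
$[0,\beta]$ where it is finite, so $\theta$ exists. By convexity $\psi_c$ decreases on
$[0,\theta]$, and the $\Q$-mean is $\psi_c'(\theta-)\in(-\infty,0]$. The last claim follows
since $Y\not\equiv0$.

(iii) We have $\Gamma(c-a)=\sup_{\beta\ge0}\{-a\beta-\psi_c(\beta)\}$. Put
$\beta_0=(1-\ve/2)\theta$. The terms with $\beta\ge\beta_0$ are at most $r-a\beta_0$, and
the others are at most $-\psi_c(\beta_0)<r$.
\end{proof}

\emph{Whenever $r\le\Gamma(c)$ we rescale space so that $\theta=1$.} We write $\Q[\,\cdot\,]$
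for expectation under $\Q$.

Cram\'er's theorem, which needs no moment assumption \cite[Section 2.2.1]{DZ}, states that
$n^{-1}\log\P(Y_n\ge an)\to-\Gamma(c+a)$ for every $a\in\R$. So for every
$\lambda<r-\Gamma(c+a)$ there are $K,R>0$ with
\begin{equation}\label{block}
e^{rK}\,\P\bigl(Y_K\ge aK,\ \inf_{s\le K}Y_s>-R\bigr)>e^{\lambda K}.
\end{equation}

\begin{lemma}\label{surv}
(i) If $\Gamma(c)<\infty$ and $x>0$, then $\P^x(\tau>t)\ge e^{-\Gamma(c)t-o(t)}$.

(ii) If $r=\Gamma(c)$, $\ve\in(0,1)$ and $b>0$, there is $a>0$ such that
$e^{rL}\P^x(\tau>L)\ge e^{(1-\ve)x-o(L)}$ as $L\to\infty$, uniformly in $b\le x\le aL$.
\end{lemma}

\begin{proof}
(i) By repeating the event of Lemma \ref{basic}(i), $Y$ can exceed any level $R$ before
$\tau$. Then repeat the event in \eqref{block} with $a=0$.

(ii) By Lemma \ref{basic}(iii), \eqref{block} holds with velocity $-a$ and
$\lambda=(1-\ve)a$ for some $a>0$. Repeat its event $\lfloor(x-R-b)^+/(aK)\rfloor$ times.
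This takes time at most $L$, contributes a factor at least $e^{(1-\ve)x-C}$, and leaves the
process alive in $[b,\infty)$. Use (i), from $b$, for the remaining time.
\end{proof}

\subsection{Some useful results on the macroscopic evolutions}

We work in the frame moving at velocity $c$. Let $P_tv(x)=\E v(x-Y_t)$ and
$f_k(u)=r(u-u^k)$, with $u^\infty=\one_{\{u=1\}}$. For $k<\infty$ and a $[0,1]$-valued
$v_0$, the \emph{$k$-flow} $v(t)=S^k_tv_0$ is the $[0,1]$-valued solution of
$v(t)=P_tv_0+\int_0^tP_{t-s}f_k(v(s))\,ds$. For $k=2$, $1-v(t,x-ct)$ is the (mild) solution
of \eqref{kpp}. An equivalent form is
\begin{equation}\label{mild}
v(t)=e^{-rkt}P_tv_0+\int_0^te^{-rk(t-s)}P_{t-s}\bigl[f_k(v(s))+rk\,v(s)\bigr]ds .
\end{equation}
The function $f_k(u)+rku$ is increasing and $(r+rk)$-Lipschitz on $[0,1]$. By Picard
iteration and Gronwall's lemma, the flow is well defined, maps tails of laws to tails of
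laws, and obeys the comparison principle. Also $S^k_t\ge S^2_t$, and $S^k_t$ is
$e^{rt}$-Lipschitz for $\|\cdot\|$.

The \emph{killed flow} from a finite measure $\mu$ on $(0,\infty)$ is
$v(t,x)=e^{rt}\P^\mu(Y_t>x,\tau>t)$. For $\phi\in C_c^\infty$ we have $\L_c\phi\in L^1$, and
both flows satisfy
\begin{equation}\label{weak}
\langle v(1)-v(0),\phi\rangle=\int_0^1\langle v(s),\L_c\phi+r\phi\rangle\,ds-r\langle B,\phi\rangle .
\end{equation}
For the $k$-flow, $B=\int_0^1v(s)^kds$. For the killed flow, Dynkin's formula applied to
$\int_{-\infty}^\cdot\phi$ gives $B(x)=r^{-1}\E^\mu[e^{r\tau};\tau\le1,Y_\tau>x]$, which
vanishes for $x\ge0$.

A \emph{$k$-wave} is the tail $v$ of a law such that, in the sense of distributions,
\begin{equation}\label{wave}
\L^*v+cv'+r(v-B)=0 .
\end{equation}
Here $B=v^k$ if $k<\infty$. If $k=\infty$, $B$ is required to be a non-increasing
right-continuous function with values in $[0,1]$ that vanishes on $\{v<1\}$. For bounded,
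monotone, right-continuous $v$ and $B$, mollification and Dynkin's formula turn \eqref{wave}
into
\begin{equation}\label{wavemild}
v=P_tv+r\int_0^tP_s(v-B)\,ds ,
\end{equation}
first almost everywhere, and then everywhere by right-continuity. In particular
$v(\pm\infty)=B(\pm\infty)$.

Under a QSD $\nu$, the variables $\tau$ and $Y_\tau$ are independent. So \eqref{weak} shows
that \emph{the tail of a QSD of rate $r$ is an $\infty$-wave, with $B(x)=\P^\nu(Y_\tau>x)$}.

\begin{lemma}\label{spread}
Let $a\in\R$ and $0<\lambda<r-\Gamma(c+a)$. There is $C$ such that, for all $k<\infty$,
all non-increasing $v_0$, all $x$ and all $t\ge C$,
\[
v_0(x)\ge Ce^{-\lambda t}\quad\Longrightarrow\quad S_t^kv_0(x+at-C)\ge0.9 .
\]
\end{lemma}

\begin{proof}
We may take $k=2$ and $x=0$. Let $\ell_\alpha$ solve $\ell'=f_2(\ell)$, $\ell(0)=\alpha$.
The flow from $\alpha\one_{(-\infty,0]}$ is at most $\ell_\alpha(s)$, so its growth rate
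$r(1-v)$ is at least $r(1-\ell_\alpha)$. Hence
\begin{equation}\label{logistic}
S_s^2(\alpha\one_{(-\infty,0]})(y)\ge\ell_\alpha(s)\,\P(Y_s\ge y).
\end{equation}
By \eqref{block}, for $s=K$ and $y=aK$ this is at least $e^{\lambda K}\alpha$ for all
$\alpha$ up to some $\alpha_0>0$. By iteration,
$S^2_{jK}v_0(ajK)\ge\min(\alpha_0,e^{\lambda jK}v_0(0))$. Choose $s_1$ with
$\ell_{\alpha_0}(s_1)\ge0.95$, write $t=jK+s$ with $s\in[s_1,s_1+K]$, and apply
\eqref{logistic} once more with $y$ a large negative constant.
\end{proof}

If $r=\Gamma(c)$, the lemma applies to every $a<0$. Therefore, for large $t$,
\begin{equation}\label{retreat}
v_0(x-)\ge1/4\quad\Longrightarrow\quad S^k_tv_0(x-o(t))\ge0.9,
\end{equation}
where $o(t)$ does not depend on $k$, $v_0$ or $x$.

We next define ancestral lines. Assume $r\le\Gamma(c)$. Let $v$ be a $k$-flow, a $k$-wave
(viewed as constant in time) or a killed flow. Fix $(t,x)$, with $x\ge0$ in the last case.
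For $s\le t$ put
\begin{align*}
\xi_s&=x-Y_s, & A_s&=r\int_0^s\kappa(t-u,\xi_u)\,du &&\text{($k$-flows and $k$-waves)},\\
\xi_s&=x-Y_s+A_s, & A_s&=\Bigl(\sup_{u\le s}Y_u-x\Bigr)^+ &&\text{(killed flows)},
\end{align*}
where $\kappa=v^{k-1}$ if $k<\infty$ and $\kappa=B$ if $k=\infty$. In each case $\xi$ is
Markov and $A$ is non-decreasing and additive.

\begin{lemma}\label{line}
The process $e^{\xi_s-A_s}v(t-s,\xi_s)$ is a $\Q$-martingale. If $\tilde v$ is of the same
kind as $v$, with the same $k$, then $e^{\xi_s-A_s}(v\wedge\tilde v)(t-s,\xi_s)$ is a
$\Q$-supermartingale.
\end{lemma}

\begin{proof}
For killed flows, time reversal gives $\P^y(Y_s>x,\tau>s)=\P(\xi_s<y)$. So
$e^{rs}v(t-s,\xi_s)$ is a $\P$-martingale, which is the first claim. The second follows
because a minimum of two martingales is a supermartingale.

In the other cases the reaction term is $r(1-\kappa)v$, so the integral equation makes
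$e^{rs-A_s}v(t-s,\xi_s)$ a $\P$-martingale. Likewise
$U_s=e^{rs-A_s}(v-\tilde v)(t-s,\xi_s)$ is a $\P$-martingale plus the drift
$re^{rs-A_s}(\kappa-\tilde\kappa)\tilde v\,ds$. On $\{v>\tilde v\}$ we have
$\kappa\ge\tilde\kappa$; for $k=\infty$ this holds because $\tilde v<1$ there. By Tanaka's
formula, applied to a c\`adl\`ag version, $U^+$ is a submartingale. It remains to write
$v\wedge\tilde v=v-(v-\tilde v)^+$.
\end{proof}

\section{Quasi-stationary distributions and traveling waves}

We first construct the QSD, and then obtain extinction and the waves from it.

\subsection{Existence of quasi-stationary distributions}

\begin{prop}\label{qsd}
Statements 2, 3 and 4 of Theorem \ref{main} are equivalent. When they hold, there is a QSD
$\nu$ with density $e^{-x}V(x)$, where $V$ is positive, non-decreasing and of at most linear
growth on $(0,\infty)$.
\end{prop}

\begin{proof}
\emph{(Non-existence.)} Let $r>\Gamma(c)$. Lemma \ref{surv}(i) excludes
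$\P^\nu(\tau>t)=e^{-rt}$. By \eqref{block} with $a=\lambda=0$, the descendants of a particle
above $R$ contain a supercritical Galton--Watson process. Since the level $R$ can be reached
from any $x>0$, the branching process survives with positive probability.

\emph{(Existence.)} Let $r\le\Gamma(c)$. As in \cite{GJ}, we look for a harmonic function
of the tilted dual process. Let $\hat\tau_x=\inf\{t\colon Y_t\ge x\}$ and
$\hat Q_tg(x)=\Q[g(x-Y_t);\hat\tau_x>t]$. For $\alpha>0$ the function
$V_\alpha(x)=\Q[\int_0^{\hat\tau_x}e^{-\alpha s}ds]$ is non-decreasing and subadditive, and
$0\le V_\alpha-e^{-\alpha t}\hat Q_tV_\alpha\le t$. Since $\Q[Y_1]\le0$, Wald's identity gives
$\Q[\hat\tau_1]=\infty$. Thus $V_\alpha(1)\to\infty$ as $\alpha\to0$.

By Helly's theorem the functions $V_\alpha/V_\alpha(1)\le1+x$ have a pointwise subsequential
limit $V$. It is positive by subadditivity, and $\hat Q_tV=V$ by dominated convergence.
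Normalize it so that $\nu(dx)=e^{-x}V(x)dx$ is a probability. The processes $Y$ and $-Y$,
killed on leaving $(0,\infty)$, are in duality with respect to Lebesgue measure
\cite[Section II.1]{Be}. Therefore
\[
\E^\nu[g(Y_t);\tau>t]=e^{-rt}\int_0^\infty e^{-y}g(y)\,\hat Q_tV(y)\,dy=e^{-rt}\nu(g).
\]

Start the branching process from one particle with law $\nu$. Its mean measure is $\nu$ at
all times. By Fatou's lemma the sum of $1+x$ over the living particles has a finite
$\liminf$ along integer times. When this sum is at most $m$, the probability of extinction
is bounded below, because $\P(Y_1<0)>0$. By L\'evy's $0$--$1$ law, extinction is almost sure.
This extends to every starting point by monotonicity, since $\nu$ has unbounded support.
\end{proof}

\subsection{Existence of traveling waves}

\begin{prop}\label{tw}
Let $k<\infty$. If $r>\Gamma(c)$, there is no $k$-wave. If $r\le\Gamma(c)$ and $\nu$ is the
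QSD of Proposition \ref{qsd}, then $S^k_t\bar\nu$ decreases to a $k$-wave.
\end{prop}

\begin{proof}
\emph{(Non-existence.)} By continuity of $\Gamma$, Lemma \ref{spread} applies with some
$a>0$. So a fixed point of the flow that dominates some $\frac12\one_{(-\infty,x]}$ is at
least $0.9$ everywhere. This rules out non-monotone fronts as well.

\emph{(Existence.)} The tail $\bar\nu$ is an $\infty$-wave, and
$r(\bar\nu-B)\ge f_k(\bar\nu)$. By comparison, $S_t^k\bar\nu$ decreases to a non-increasing
stationary solution $v\le\bar\nu$. As $f_k(v(-\infty))=0$, it suffices to show that
$v\not\equiv0$.

We have $\kappa\le\bar\nu$, and $\bar\nu(y)\ge e^{-y}V(y)$ for $y>0$. Use Lemma \ref{line}
and Jensen's inequality under the probability
$V(\xi_t)\one_{\{\hat\tau_x>t\}}\Q/V(x)$. For $x>0$ this gives
\[
e^xS^k_t\bar\nu(x)\ge V(x)\,e^{-rG(x)/V(x)},\qquad G=\int_0^\infty\hat Q_s(V\bar\nu)\,ds .
\]
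By duality, $\int_0^1G=\int_0^\infty V\bar\nu\,g$, where $g(y)$ is the mean time that $Y$,
started from $y$ under $\Q$, spends in $(0,1)$ before $\tau$. The function $g$ is bounded
because $\Q(Y_1<0)>0$, and $V\bar\nu$ is integrable. So $G(x)<\infty$ for some $x$, and then
$v(x)>0$.
\end{proof}

\subsection{Uniqueness}

For $k=2$ the uniqueness below is also a consequence of \cite{ABM}.

\begin{prop}\label{uniq}
Let $r\le\Gamma(c)$, let $X$ be non-lattice, and let $2\le k\le\infty$. The $k$-wave is
continuous and unique up to translation. If an $\infty$-wave $v$ equals $1$ on
$(-\infty,0)$ and its function $B$ vanishes on $[0,\infty)$, then $v=\bar\nu$. In particular
the QSD is unique.
\end{prop}

\begin{proof}
Let $\sigma=\min\{j\in\mathbb N\colon Y_j<0\}$, which is finite $\Q$-a.s., and let
$H=-Y_\sigma$. We use two classical facts \cite[Chapters XII and XVIII]{Fe}. First,
$\sum_{j\ge0}\Q(Y_j\in\cdot\,,\sigma>j)$ is the renewal measure of the weak ascending ladder
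heights. Hence $\Q[e^H]\le e^r\sum_j\Q[e^{-Y_j};\sigma>j]<\infty$. Second, by the
Wiener--Hopf factorization, $H$ is not carried by any $h\mathbb Z$, since $Y_1$ is not.

Let $v$ be a $k$-wave. Lemma \ref{line} and dominated convergence give
\begin{equation}\label{ladder}
v(x)=\Q\bigl[e^{H-A_\sigma}v(x+H)\bigr].
\end{equation}
Choose $\delta>0$ with $\Q[e^H;H\le\delta]\le1/2$. Then $v(x)\le2\Q[e^H]v(x+\delta)$, so $v>0$.

By Helly's theorem, any sequence $x_n\to\infty$ has a subsequence along which
$v(x_n+\cdot)/v(x_n)$ converges pointwise to a finite non-increasing $g$. As $x\to\infty$,
$A_\sigma\to0$. So $\phi(z)=e^zg(z)$ solves $\phi=\Q[\phi(\cdot+H)]$. Deny's theorem
\cite{De} states that, when the support of $H$ generates a dense subgroup, a non-negative
locally integrable solution of this equation is a.e.\ a mixture of exponentials
$e^{\lambda z}$ with $\Q[e^{\lambda H}]=1$. Only $\lambda=0$ qualifies. Since $g$ is monotone
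and $g(0)=1$, we conclude that
\begin{equation}\label{ratio}
v(x+z)/v(x)\to e^{-z}\quad\text{as $x\to\infty$, locally uniformly in $z$.}
\end{equation}

By \eqref{ladder}, $\Pi\phi(y)=\Q[e^{H-A_\sigma}(v\phi)(y+H)]/v(y)$ is a Markov kernel. Start
its chain from a fixed $x$. It moves to the right, and each step exceeds $\delta$ with
probability at least $1/2$. So it tends to infinity, and visits an interval of length
$\delta$ at most twice on average. From $y\in[x,L]$, it jumps beyond $L+R$ with probability
at most $\Q[e^H]v(L+R)/v(y)\le Ce^{-(L+R-y)/2}$, by \eqref{ratio}. Hence it misses $[L,L+R]$
with probability at most $C'e^{-R/2}$, uniformly in $L\ge x$.

Let $\tilde v$ be another $k$-wave and $\rho=\min(1,\tilde v/v)$. By Lemma \ref{line},
$\Pi\rho\le\rho$. Thus $\rho(x)\ge(1-C'e^{-R/2})\inf_{[L,L+R]}\rho$. Both waves satisfy
\eqref{ratio}, so
\[
\rho(x)\ge\limsup_{L\to\infty}\rho(L)\qquad\text{for every }x .
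\]
Taking $\tilde v=v(\cdot+z)$ with $z>0$ gives $v(x+z)\ge e^{-z}v(x)$, so $v$ is continuous.
In general, one of $\tilde v/v$ and $v/\tilde v$ has $\limsup$ at least $1$, so any two
$k$-waves are ordered. Let $a_0$ be the infimum of the $a$ with $\tilde v(\cdot-a)\ge v$. It
is finite, and by continuity $\tilde v(\cdot-a_0)=v$.

For the last claim, we have $v=\bar\nu(\cdot-a)$, and $a\ge0$ because $\bar\nu<1$ on
$(0,\infty)$. Equation \eqref{wave} determines $B$, so $\P^\nu(Y_\tau>-a)=B(0)=0$. Suppose
$a>0$, and let $I=-\inf_{s\le1}(Y_s-Y_0)$. The event $(I-a)^+<Y_0<I$ has positive
$\P^\nu$-probability, and on it $Y_\tau>-a$. This is a contradiction, so $a=0$.
\end{proof}

\section{Selection by particle systems}

\subsection{Relaxation of light profiles}

In this subsection $r=\Gamma(c)$ and $X$ is non-lattice.

\begin{lemma}\label{flat}
Let $T_n\to\infty$ and $\ve_n\downarrow0$. Let each $v_n$ be a $k_n$-flow or a killed flow,
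started from a law, with $v_n(0,x)\le e^{\ve_nT_n-(1-\ve_n)x}$ for all $x$. Suppose that
$x_n\ge-o(T_n)$ (with $x_n\ge0$ for killed flows) and $v_n(T_n,x_n)\ge e^{-o(T_n)}$. Then,
for every $s\in\R$,
\[
\liminf_{n\to\infty}\ v_n(T_n+s,x_n)/v_n(T_n,x_n)\ge1 .
\]
\end{lemma}

\begin{proof}
We drop the index $n$. For a state $(t,y)$ with $v(t,y)>0$, let $D_u$ be the martingale of
Lemma \ref{line} divided by its initial value. Let $\M_{t,y}=D_t\cdot\Q$ be the law of the
ancestral line. For $m\le t$ put
\[
\mathcal E_m(t,y)=\Q[D_m\log D_m]+\Q[D_mA_m].
\]
Both terms are non-negative.

\emph{Step 1: the entropy is sublinear.} Start from $(T,x)$ and put $F=D_Te^{A_T}\ge D_T$.
We have $\xi_T\le x+J$, where $J=\sup_{u\le T}(Y_u-Y_T)$. By the hypotheses,
\[
F=\frac{e^{\xi_T}v(0,\xi_T)}{e^xv(T,x)}\le e^{o(T)+\ve J}.
\]
Time reversal and Doob's $L^2$ inequality for the $\Q$-submartingale $e^{-Y/2}$ give
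$\Q[e^J]\le4e^{rT}$. With $p=1/\ve$, Jensen's inequality yields
\[
\mathcal E_T(T,x)=\M_{T,x}[\log F]\le\frac{\log\Q[F^p]}{p-1}
\le\frac{p\,o(T)+rT+\log4}{p-1}=o(T).
\]
Fix $m$. By the Markov property,
$\sum_{0\le i<\lfloor T/m\rfloor}\M_{T,x}[\mathcal E_m(T-im,\xi_{im})]\le\mathcal E_T(T,x)$.
So there is $i=i_n$ in this range with
\begin{equation}\label{small}
\M_{T,x}[\mathcal E_m(T-im,\xi_{im})]\to0 .
\end{equation}

\emph{Step 2: supports.} Let $\Sigma_u$ be the support of $Y_u$, so that
$\Sigma_u+\Sigma_{u'}\subset\Sigma_{u+u'}$. Fix $\delta>0$. We claim that, for large $j$,
\begin{equation}\label{dense}
\Q\bigl(\Sigma_{j-s}\cap(Y_j-\delta,Y_j)\ne\emptyset\bigr)\ge1-\delta .
\end{equation}
The group $\bigcup_{l\in\mathbb N}(\Sigma_l-\Sigma_l)$ is dense. Given $R$, choose finitely
many of its elements $a_q-b_q$, with $a_q,b_q\in\Sigma_{l_q}$, that meet every open interval
of length $\delta$ in $[-R-1,R+1]$. Put $l=\sum l_q$ and $z_0=\sum b_q$. Then $\Sigma_l$
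contains $z_0$ and all the points $z_0+a_q-b_q$.

With probability tending to one as $u\to\infty$, one of the successive increments of $Y$ of
duration $l$ in $[0,u]$ lies within $1$ of $z_0$. Replacing this increment by the points
above shows that $\Sigma_u$ meets every open interval of length $\delta$ in $[Y_u-R,Y_u+R]$.
The law of $Y_j-Y_{j-s}$ does not depend on $j$, so \eqref{dense} follows by taking $R$
large. Fix such a $j>|s|$, and put $m=j+|s|$.

\emph{Step 3: states of small entropy.} Consider any sequence of flows and states $(t,y)$
with $\mathcal E_m(t,y)\to0$. By Pinsker's inequality, $D_u\to1$ in $L^1(\Q)$ for $u\le m$.
Hence also $A_m\to0$ in probability. So, in $\Q$-probability,
\[
\xi_u-(y-Y_u)\to0,\qquad v(t-u,\xi_u)/v(t,y)\to e^{Y_u}.
\]
As $v$ is non-increasing in space, it follows that
\[
\liminf\ v(t-u,y-z)/v(t,y)\ge e^{z'}\qquad\text{whenever $z'\in\Sigma_u$ and $z>z'$.}
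\]
Take $u=j-s$ and, on the event in \eqref{dense}, $Y_j-\delta<z'<z<Y_j$. On that event,
along subsequences where the limits at time $j$ hold almost surely, the ratio
$v(t-j+s,\xi_j)/v(t-j,\xi_j)$ has $\liminf$ at least $e^{-\delta}$. Writing
$\rho(t,y)=\min(1,v(t+s,y)/v(t,y))$, we obtain
\begin{equation}\label{local}
\liminf\ \M_{t,y}[\rho(t-j,\xi_j)]\ge(1-\delta)e^{-\delta}.
\end{equation}

\emph{Step 4.} By Lemma \ref{line} with $\tilde v=v(\cdot+s,\cdot)$, the process
$\rho(T-u,\xi_u)$, $u\le T-|s|$, is an $\M_{T,x}$-supermartingale. Evaluate it at $u=im+j$
and use \eqref{small} and \eqref{local}. This gives
$\liminf\rho(T,x)\ge(1-\delta)e^{-\delta}$, and $\delta$ is arbitrary.
\end{proof}

Say that a law $\mu$ is \emph{$(\ve,T)$-light from $y$} if
\[
\bar\mu(y+x)\le e^{\ve T-(1-\ve)x}\qquad\text{for }0\le x\le T/\ve .
\]

\begin{prop}\label{relax}
Fix $k\le\infty$ and $b,p,\delta>0$. There are $\ve\in(0,1)$, $T_0$ and $k_0$ such that the
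following holds for all $T\ge T_0$ and all $\mu$ that are $(\ve,T)$-light from $0$.

(a) If $\bar\mu(0-)\ge1/4$, then $d(S^{k'}_T\bar\mu,\pi_k)\le\delta$. Here $k'=k$ if
$k<\infty$, and $k'$ is any integer $\ge k_0$ if $k=\infty$.

(b) If $\mu$ is carried by $(0,\infty)$ and $\bar\mu(b)\ge p$, then
$\|\P^\mu(Y_T>\cdot\mid\tau>T)-\bar\nu\|\le\delta$.
\end{prop}

\begin{proof}
Suppose there are counterexamples $\mu_n$ with $\ve_n\downarrow0$, $T_n\to\infty$, and
$k'_n\to\infty$ if $k=\infty$. Move the mass beyond $T_n/\ve_n$ to that point. For large $n$
this changes the flow at time $T_n$ by at most
$e^{rT_n}\bar\mu_n(T_n/\ve_n)\le e^{-T_n}$. The modified flows $v_n$ satisfy the initial bound
of Lemma \ref{flat}.

In case (a), let $y_n$ be a median of the law with tail $v_n(T_n)$, and put
$u_n(s,x)=v_n(T_n+s,y_n+x)$. By \eqref{retreat}, $y_n\ge-o(T_n)$. In case (b), put
$u_n(s,x)=v_n(T_n+s,x)/v_n(T_n,0)$, which is constant in $x\le0$. By Lemma \ref{surv}(i),
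$v_n(T_n,0)\ge e^{-o(T_n)}$, so the modification is negligible here too.

For $s\in[0,1]$ the functions $u_n$ are bounded by $e^r$. Apply Lemma \ref{flat} at time
$T_n$ with shift $s$, and at time $T_n+s$ with shift $-s$, along subsequences on which
$u_n(0,x)$, respectively $u_n(s,x)$, stays away from zero. We get
\[
u_n(s,x)-u_n(0,x)\to0\qquad\text{for all }s\in[0,1],\ x\in\R .
\]

Let $B_n$ be the function in \eqref{weak} for $u_n$. By Helly's theorem we may assume that
$u_n(0)$ and $B_n$ converge pointwise. The right-continuous versions $v$ and $B$ of the limits
solve \eqref{wave}. In case (a), $B=v^k$ if $k<\infty$, and $B=0$ on $\{v<1\}$ if $k=\infty$.
Since $v(\pm\infty)=B(\pm\infty)$, these limits are $0$ or $1$. As $v(0-)\ge1/2\ge v(0)$, $v$
is a $k$-wave. In case (b), $v=1$ on $(-\infty,0)$ and $B=0$ on $[0,\infty)$. Hence
$v(+\infty)=0$ and $B\le1$, so $v$ is an $\infty$-wave.

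By Proposition \ref{uniq}, $v$ is a translate of $\bar\pi_k$ in case (a), and $v=\bar\nu$ in
case (b). It is continuous, so the tails $u_n(0)$ converge uniformly. This contradicts the
choice of $\mu_n$.
\end{proof}

\subsection{Tournaments}

Assume $\E|X_1|<\infty$. We stay in the moving frame, so particle $i$ is driven by a copy
$Y^i$ of $Y$. The first two lemmas hold for all $r$ and $c$.

\begin{lemma}\label{hydro}
Let $t,\delta>0$. Put $k'=k$ if $k<\infty$, and let $k'$ be any large enough integer if
$k=\infty$. Then $\P(\|\bar\mu^N_t-S^{k'}_t\bar\mu^N_0\|>\delta)\to0$ as $N\to\infty$,
uniformly in the initial configuration.
\end{lemma}

\begin{proof}
Write $v^N_s=\bar\mu^N_s$ and $v_s=S_s^{k'}v^N_0$. Tournaments increase $v^N(y)$ by $1/N$ at
rate $Nf_k(v^N(y))$. With $g_s(y)=\P(y+Y_{t-s}>x)$ we have $P_{t-s}v^N_s(x)=\mu^N_s(g_s)$. So
\[
P_{t-s}v^N_s(x)-P_tv^N_0(x)-\int_0^sP_{t-u}f_k(v^N_u)(x)\,du
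\]
is a martingale. It consists of compensated jumps of size at most $1/N$, occurring at rate
$rN$, and of one martingale bounded by $1/N$ for each stretch of free motion of a particle.
These are orthogonal, and there are on average at most $N+rNt$ stretches. So the variance is
at most $(1+2rt)/N$. For $k<\infty$, $v^N$ therefore satisfies \eqref{mild} up to an error
$O(N^{-1/2})$ in $L^2$, uniformly in $x$. Gronwall's lemma gives
$\sup_x\E|v^N_t(x)-v_t(x)|=O(N^{-1/2})$.

Let $k=\infty$. Since $f_\infty\ge f_{k'}$, the same argument bounds $\E(v_t-v^N_t)^+$. For the
other direction put $\alpha=1-\delta/4$ and note that
$\alpha f_\infty(u)\le f_{k'}(\alpha u)+r\alpha^{k'}$. So $\alpha v^N$ is an approximate
subsolution with source $r\alpha^{k'}$, and Gronwall's lemma gives
\[
\sup_x\E\bigl(\alpha v^N_t(x)-v_t(x)-\alpha^{k'}(e^{rt}-1)\bigr)^+=O(N^{-1/2}).
\]
Take $k'$ so large that $\alpha^{k'}e^{rt}\le\delta/4$.

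The same estimates hold for left limits in $x$. By monotonicity, it suffices to apply them
at $O(1/\delta)$ quantiles of $v_t$.
\end{proof}

We locate a law $\mu$ by $\gamma(\mu)=2\int_{1/4}^{3/4}q_\mu(u)\,du$, where $q_\mu$ is its
quantile function. Note that $\bar\mu(\gamma(\mu)-)\ge1/4$. Write $\gamma_t=\gamma(\mu^N_t)$.

\begin{lemma}\label{push}
Fix $L>0$ and $y\in\R$. As $N\to\infty$, $\E[\gamma_L-\gamma_0]\ge y-o(1)$, uniformly over
the configurations with $S^2_L\bar\mu^N_0(\gamma_0+y)\ge0.9$.
\end{lemma}

\begin{proof}
By Lemma \ref{hydro}, with probability tending to one $\bar\mu^N_L(\gamma_0+y)>3/4$, and then
$\gamma_L\ge\gamma_0+y$. Tournaments only move particles to the right, and $\gamma$ is
non-decreasing and $(2/N)$-Lipschitz in each position. So always
$\gamma_L-\gamma_0\ge-\frac2N\sum_i|Y^i_L|$, and these variables are uniformly integrable.
\end{proof}

\begin{prop}\label{speed}
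If $r\le\Gamma(c)$, then $c_{N,k}\le c$ for all $N$. If $r>\Gamma(c)$, then $c_{N,k}>c$ for
all large $N$.
\end{prop}

\begin{proof}
Each particle is copied at rate $r$. If $r\le\Gamma(c)$, then $\psi_c(1)=-r$, so
$\E\sum_ie^{x_i(t)}$ is non-increasing. By Jensen's inequality,
\begin{equation}\label{cap}
\E\gamma_t\le\E\max_ix_i(t)\le\log\sum_ie^{x_i(0)} .
\end{equation}
If $r>\Gamma(c)$, Lemma \ref{spread} applies with some $a>0$. For large $L$, every
configuration then satisfies the hypothesis of Lemma \ref{push} with $y=2$. For large $N$ we
get $\E\gamma_{jL}\ge\gamma_0+j$ for all $j$.
\end{proof}

\begin{prop}\label{selT}
Let $r=\Gamma(c)$ and let $X$ be non-lattice. Modulo translations and permutations, the
system has a unique stationary law, and under it $\E\,d(\mu^N,\pi_k)\to0$.
\end{prop}

\begin{proof}
\emph{Stationarity.} Choose $z\in\R$ and $h>0$ such that both $X_1<z$ and $X_1>z+h$ have
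positive probability. For this step, give each particle a fresh driving process when it is
moved. Consider the following event. During $[0,1]$ there is no tournament, a chosen
rightmost particle has $X$-increment above $z+h$, and the others have increments below $z$.
During a short further interval, all driving processes oscillate by less than $h/4$, and
exactly $N-1$ tournaments occur, moving the other particles one by one onto the leader. (For
$k=\infty$ the leftmost particle is automatically one that has not yet been moved.) The
probability of this event is positive. Neither it nor the resulting law of the configuration,
modulo translations and permutations, depends on the initial configuration. By Doeblin's
theorem there is a unique stationary law, and the system converges to it in total variation.

\emph{The tail is usually light.} Fix $\ve\in(0,1)$. By Lemma \ref{basic}(iii), Lemma
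\ref{spread} applies with velocity $-a$ and $\lambda=(1-\ve)a$, for some $a>0$. Let $T$ be
large and $L=2T/(a\ve)$. By \eqref{retreat}, every law $\mu$ satisfies
$S^2_L\bar\mu(\gamma(\mu)-o(T))\ge0.9$.

Suppose $\mu$ is not $(\ve,T)$-light from $\gamma(\mu)$. Then
$\bar\mu(\gamma(\mu)+x)>e^{\ve T-(1-\ve)x}$ for some $x\le T/\ve$, and necessarily
$(1-\ve)x>\ve T$. Put $t=(x-\ve T)/a\in[\ve^2T/a,L/2]$. Then
$\bar\mu(\gamma(\mu)+x)\ge e^{\ve^2T}e^{-\lambda t}$, so Lemma \ref{spread} gives
$S^2_t\bar\mu(\gamma(\mu)+\ve T-C)\ge0.9$. By \eqref{retreat},
$S^2_L\bar\mu(\gamma(\mu)+\ve T-o(T))\ge0.9$.

Let $G_s$ be the event that $\mu^N_s$ is not $(\ve,T)$-light from $\gamma_s$. For $N$ large
given $T$, Lemma \ref{push} yields
\[
\E[\gamma_{s+L}-\gamma_s]\ge\ve T\,\P(G_s)-o(T)\qquad\text{for all }s\ge0 .
\]
By \eqref{cap}, the integral of the left side over $s\in[0,t]$ is bounded above as
$t\to\infty$. Hence the stationary probability of $G_0$ satisfies
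\begin{equation}\label{often}
\lim_{T\to\infty}\limsup_{N\to\infty}\P(G_0)=0 .
\end{equation}

\emph{Conclusion.} Given $\delta$, take $\ve$ and $T_0$ from Proposition \ref{relax}(a), and
let $T\ge T_0$. By that proposition and Lemma \ref{hydro}, outside $G_0$ we have
$d(\mu^N_T,\pi_k)\le2\delta$ with conditional probability tending to one. So in equilibrium
$\limsup_N\E\,d(\mu^N,\pi_k)\le2\delta+\limsup_N\P(G_0)$. Let $T\to\infty$, using
\eqref{often}, and then $\delta\to0$.
\end{proof}

\subsection{The Fleming--Viot system}

Here $r=\Gamma(c)$, $X$ is non-lattice, and no integrability is assumed. Particle $i$ is
driven by $Y^i$. Let $Z_t$ be the product of the factors $1-j/N$ over the exit times up to
$t$, where $j$ is the number of particles exiting at that time. Thus $Z=0$ from the first
restart on. The next lemma is a version of a standard estimate \cite{Vi,CDGR}.

\begin{lemma}\label{fv1}
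Let $0\le f\le1$ be measurable and $\mu=\mu^N_0$. Then $Z_t\mu^N_t(f)$ has mean
$\E^\mu[f(Y_t);\tau>t]$ and variance at most $3/N$.
\end{lemma}

\begin{proof}
Put $g_s(y)=\E^y[f(Y_{t-s});\tau>t-s]$, with $g_s=0$ on $(-\infty,0]$, and
\[
M_s=Z_s\mu^N_s(g_s),\qquad
M'_s=M_s^2-\frac{Z_s^2}{N}\mu^N_s(g_s^2)=\frac{Z_s^2}{N^2}\sum_{i\ne l}g_s(x_i)g_s(x_l).
\]
By independence, both are martingales from one relocation up to and including the next exit.
The relocation of $j$ particles, with the accompanying change from $Z$ to $Z'=Z(1-j/N)$,
preserves the conditional mean of $M$ and adds variance at most $Z^2j/N^2$. It multiplies the
conditional mean of $Z^2\mu^N(g^2)/N$ by $1-j/N$. So it raises the mean of $M'$ by at most
$2Z^2j/N^2\le2(Z-Z')/N$, and these amounts sum to at most $2/N$. Stop at the $n$-th exit time
and let $n\to\infty$; both processes are bounded, and vanish in the limit at a restart. We get
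$\E M_t=M_0$ and $\E M_t^2\le\E M'_t+1/N\le M_0^2+3/N$.
\end{proof}

The role of \eqref{cap} will be played by the non-negativity of
$\Phi_t=\log\int e^x\mu^N_t(dx)$. We first control rare episodes of heavy killing.

\begin{lemma}\label{fv2}
There are $s_0,b,p>0$ and, for each $L>0$, a constant $C$, such that the following hold
uniformly in the initial configuration.

(i) For $t\ge s_0$, $\P(\bar\mu^N_t(b)<p)$ is exponentially small in $N$, uniformly in $t$.

(ii) If $\bar\mu^N_0(b)\ge p$, then $\P(Z_L<e^{-C})$ is exponentially small in $N$.

(iii) $\E[((\Phi_s-\Phi_0)^+)^2]\le CN^2$ for $s\le L$.
\end{lemma}

\begin{proof}
(i) Take $s_0$ and $b\le x_*/2$ from Lemma \ref{basic}(i) with $x=x_*/2$, and let $2p$ be the
probability of the event described there. Relocations move particles to the right, and
restarts put them at $x_*$. So $x_i(t)>b$ whenever the increments of $Y^i$ on $[t-s_0,t]$
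realize that event. These $N$ events are independent.

(ii) Let $n_i$ be the largest number of non-overlapping intervals in $[0,L]$ in which $Y^i$
has a fall of size $b/2$. It is bounded by the counting variable of a renewal process, so it
has exponential moments. Thus, for a suitable $C_1$, $\sum_i(1+n_i)\le C_1N$ except with
exponentially small probability. Before the first restart, particle $i$ can be relocated
above $b/2$ at most $1+n_i$ times in $[0,L]$.

By Lemma \ref{surv}(i) there is $p'>0$ such that, except with exponentially small
probability, at least $p'N$ particles stay above $b/2$ until time $L$ or the first restart.
While $p'N$ particles are above $b/2$, each relocation lands there with conditional
probability at least $p'$. By a binomial bound, except with exponentially small probability
there are at most $2C_1N/p'$ relocations. On these events no restart occurs. Since
$-\log(1-j/N)\le j/(p'N)$ for $j\le(1-p')N$, we get $-\log Z_L\le2C_1/p'^2$.

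(iii) Let $U_i=\sup_{u\le u'\le L}(Y^i_{u'}-Y^i_u)$. It has all moments: deleting the jumps
below $-1$ only increases it, and leaves a process with exponential moments on both sides.
Consider the larger of $x_*$ and the running maximum of the system since time $0$, or since
the last restart before $s$. Relocations do not raise it. A stretch of free motion of
particle $i$ raises it by at most $U_i$. At most $1+n_i$ such stretches raise it at all,
since each but the last contains a fall of size $b/2$. Hence
$\Phi_s-\Phi_0\le\log N+x_*+\sum_i(1+n_i)U_i$.
\end{proof}

\begin{prop}\label{selFV}
Statement III(b) of Theorem \ref{main} holds.
\end{prop}

\begin{proof}
Fix $L$, let $\mu=\mu^N_0$ satisfy $\bar\mu(b)\ge p$, and put $\Delta=\Phi_L-\Phi_0$. Since
$\E^ye^{Y_L}=e^{y-rL}$, Lemma \ref{fv1} and monotone convergence give
$\E[Z_Le^{rL+\Delta}]\le1$. On $\{Z_L\ge e^{-C}\}$ we use the inequality
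\[
\Delta\le Z_Le^{rL+\Delta}-\log(Z_Le^{rL}).
\]
On the complement we use Lemma \ref{fv2}(ii), (iii) and the Cauchy--Schwarz inequality. By
Lemma \ref{fv1}, $Z_L$ concentrates around $\P^\mu(\tau>L)\ge p\,\P^b(\tau>L)>0$. Therefore,
uniformly in such $\mu$,
\begin{equation}\label{drift}
\E\Delta\le1-\log\bigl(e^{rL}\P^\mu(\tau>L)\bigr)+o(1)\qquad(N\to\infty).
\end{equation}

Given $\delta$, take $\ve$ and $T_0$ from Proposition \ref{relax}(b), take $a$ from Lemma
\ref{surv}(ii), and put $L=T/(a\ve)$ with $T\ge T_0$ large. By Lemma \ref{surv}(i), the
logarithm in \eqref{drift} is at least $-o(T)$. If $\mu$ is not $(\ve,T)$-light from $0$, then
$\bar\mu(x)>e^{\ve T-(1-\ve)x}$ for some $x\in[\ve T,aL]$. By Lemma \ref{surv}(ii), the
logarithm is then at least $\ve T-o(T)$.

Let $G_s$ be the event that $\mu^N_s$ is not $(\ve,T)$-light from $0$ or has
$\bar\mu^N_s(b)<p$. By Lemma \ref{fv2}(i), (iii), the second possibility contributes $o(1)$
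both to $\P(G_s)$ and to $\E(\Phi_{s+L}-\Phi_s)^+$. So for $N$ large given $T$,
\[
\E[\Phi_{s+L}-\Phi_s]\le o(T)-\ve T\,\P(G_s)\qquad\text{for all }s\ge s_0 .
\]
Integrate over $s\in[s_0,t]$. Since $\Phi\ge0$ and $\E\Phi_s$ is locally bounded, we obtain
\[
\lim_{T\to\infty}\limsup_{N\to\infty}\limsup_{t\to\infty}\frac1t\int_0^t\P(G_s)\,ds=0,
\]
uniformly in the initial configuration.

Outside $G_s$, apply Lemma \ref{fv1} from time $s$, with $f=1$ and with the indicators of
$O(1/\delta)$ open or closed half-lines. With conditional probability tending to one,
$\bar\mu^N_{s+T}$ is uniformly within $\delta$ of $\P^{\mu^N_s}(Y_T>\cdot\mid\tau>T)$. By
Proposition \ref{relax}(b) it is then within $2\delta$ of $\bar\nu$. Average over $s$, and let
$N\to\infty$, then $T\to\infty$, then $\delta\to0$. The statement on stationary laws follows
by integrating over the initial configuration and using Fatou's lemma for bounded functions.
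\end{proof}

\subsection{Proof of Theorem \ref{main}}

The equivalences in I are Propositions \ref{qsd}, \ref{tw} and \ref{speed}. They show that
$1/r$ is minimal exactly when $r=\Gamma(c)$. If $r=\Gamma(c)$, every $c'<c$ satisfies {\bf B}
and, by Lemma \ref{basic}(iii), $\Gamma(c')<r$. So $c$ is minimal. If $r<\Gamma(c)$, lower
semicontinuity gives $r<\Gamma(c')$ for all $c'$ near $c$. At most one velocity violates
{\bf B}, so $c$ is not minimal.

Part II, apart from \eqref{link}, follows from Propositions \ref{tw} and \ref{uniq}. Write
$\E e^{izY_t}=e^{t\Psi(z)}$. For any wave, $v$ and $B$ are tails of laws. By \eqref{wavemild},
their characteristic functions $\varphi_v$ and $\varphi_B$ satisfy
$(r+\Psi)\varphi_v=r\varphi_B$. For $\pi_k$ these laws are those of $\chi_1$ and
$\min_i\chi_i$. For $\nu$ they are those of $\eta$ and $\zeta$. Multiplying the two identities
crosswise shows that both sides of \eqref{link} have characteristic function
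$r^{-1}(r+\Psi(z))\,\E e^{iz\chi_1}\,\E e^{iz\eta}$.

In III, Proposition \ref{speed} applied to $c$ and to every $c'<c$ gives $c_{N,k}\to c$. The
remaining statements are Propositions \ref{selT} and \ref{selFV}. \qed

\end{document}
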